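\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{htpthm}{Theorem \ref{htp}}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qa}{\mathbb Q^{\mathrm{alg}}}
\newcommand{\Qab}{\mathbb Q^{\mathrm{ab}}}
\newcommand{\Qtr}{\mathbb Q^{\mathrm{tr}}}
\newcommand{\Ztr}{\mathbb Z^{\mathrm{tr}}}
\newcommand{\Qcm}{\mathbb Q^{\mathrm{cm}}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}

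\title[Undecidability of totally real rings]{Undecidability of totally real rings and their non-big extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove J. Robinson's conjecture that the ring of integers of every totally real field is undecidable. In fact one formula defines $\Z$ in every ring of algebraic integers contained in a non-big extension of a totally real field. This yields a large class of undecidable fields, of which $\Q^{(2)}$ is one. We also prove that Hilbert's tenth problem is unsolvable over the ring of all totally real integers.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this note is a problem that goes back to A. Tarski and J. Robinson.

\begin{problem}
Let $L$ be an infinite algebraic extension of $\Q$, with ring of integers $\OO_L$. When are $\Th(\OO_L)$ and $\Th(L)$ undecidable?
\end{problem}

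The ring of all algebraic integers is decidable \cite{VD}, and so is the field $\Qtr$ of all totally real numbers \cite{FHV}. On the other hand, J. Robinson \cite{JR} proved in 1962 that the ring $\Ztr$ of all totally real integers is undecidable. She conjectured the same for the ring of integers of every totally real field (see \cite[\S2]{MRS1}). Her method counts the integers whose conjugates all lie in $(0,t)$, and it needs these sets to be finite and arbitrarily large for suitable $t$. This is the case, for instance, under the Northcott property \cite{VV}.

Let $K^{(d)}$ be the compositum of the extensions of a field $K$ of degree at most $d$. Combining Robinson's method with a study of units, C. Martinez-Ranero, J. Utreras and C. Videla \cite{MUV} showed that the field $\Q^{(2)}$ is undecidable. They conjectured that so is $K^{(d)}$ for every number field $K$. C. Springer \cite{Sp1,Sp2} extended their argument to other CM fields.

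Call an algebraic extension $L/K$ \emph{non-big} if there are a prime $p$ and an integer $s$ such that no finite subextension of $L/K$ has degree divisible by $p^{s+1}$. B. Mazur, K. Rubin and A. Shlapentokh \cite{MRS1} defined $\Z$ in $\OO_L$ whenever $L/\Q$ is non-big, and so settled the conjecture of \cite{MUV}. Very recently Springer \cite{Sp3} defined $\Z$ in the ring of integers of $\Qab$, and then Mazur, Rubin and Shlapentokh \cite{MRS2} did so for every abelian extension of $\Q$.

We prove the following.

\begin{mainthm}
There is a formula without parameters with the following property. If $L$ is a non-big extension of a totally real field, of finite or infinite degree over $\Q$, then the formula defines $\Z$ in every subring $R$ of $\OO_L$. Hence $\Th(R)$ is undecidable, and so is $\Th(L)$ whenever $\OO_L$ is definable in $L$.
\end{mainthm}

For totally real $L$ this is J. Robinson's conjecture. The theorem contains the definability results for $\Z$ just quoted, although the formula of \cite{MRS1} has fewer quantifier alternations than ours. It applies to all CM fields, to $k\Qab$ for every number field $k$, and to $K^{(d)}$ for every totally real $K$. It also applies to every pronilpotent Galois extension of a totally real field, since complex conjugations then lie in the normal Sylow $2$-subgroup. The two decidable examples above show that neither the hypothesis on $L$ nor the definability of $\OO_L$ can simply be dropped. For fields we obtain:

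\begin{cor}\label{fields}
Let $L/\Q$ be a Galois extension whose local degree at each prime is finite. If $L$ is non-big over a totally real subfield, then $\Z$ is definable in $L$ and $\Th(L)$ is undecidable. This holds for $L=K^{(d)}$ whenever $d\ge1$ and $K/\Q$ is totally real and Galois with finite local degrees.
\end{cor}

The case $K=\Q$, $d=2$ is the theorem of \cite{MUV}. For a field that is neither abelian nor non-big over $\Q$, let $K$ be the compositum of fields $F_n$, $n\geq 1$, where $F_n$ is a totally real $S_n$-extension of $\Q$ in which the first $n$ primes split completely.

One would like to have these results for the existential theory as well. We achieve this for the largest of the totally real rings and for its finite extensions.

\begin{thm}\label{htp}
Let $L$ be a finite extension of $\Qtr$. No algorithm decides whether a polynomial with integer coefficients has a zero in $\OO_L$. In particular, Hilbert's tenth problem over $\Ztr$ is unsolvable.
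\end{thm}

The earlier results of this kind for rings of integers of infinite extensions rest on abelian varieties whose rank does not grow (see \cite{MRS3}). That method is not available here, because nonzero abelian varieties have infinite rank over $\Qtr$ \cite{FP}. We use roots of unity and capacity theory instead.

For background on these questions see J. Koenigsmann \cite{K} and A. Shlapentokh \cite{S}.

\section{Undecidability}

We begin with some notation. Let $\Qa\subset\mathbb C$ be the field of algebraic numbers, and put $\Qcm=\Qtr(i)$. This is a Galois extension of $\Q$, and each of its embeddings into $\mathbb C$ commutes with complex conjugation $z\mapsto\bar z$. For $\alpha\in\Qa$, let $N(\alpha)$ be the geometric mean of the absolute values of the conjugates of $\alpha$. The function $N$ is multiplicative, and $N(\alpha)\geq1$ for nonzero algebraic integers. So $N(\alpha)\leq N(\beta)$ whenever $\alpha$ divides $\beta\neq0$. Unless another ring is named, divisibility and congruences refer to the ring of all algebraic integers. Formulas are in the language of rings, and $\mathbb N$ contains $0$.

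Our first lemma replaces the finite sets of J. Robinson by sets that do not depend on the field. The idea of playing a congruence against a size estimate is familiar from \cite{DPR} and \cite{DL}.

\begin{lemma}\label{finite}
Let $n\in\mathbb N$, and put
$$b=\prod_{j=0}^n(j^2+1),\qquad t=b^{n+2}+1,\qquad m=\prod_{j=0}^n(j^2+t).$$
If $y\in\Ztr$ satisfies $y^2+1\mid b$ and $y^2+t\mid m$, then $y\in\{0,\pm1,\dots,\pm n\}$.
\end{lemma}
\begin{proof}
Let $z=\prod_{j=0}^n(j^2-y^2)$. Since $z\equiv m$ modulo $y^2+t$, we have $y^2+t\mid z$. Every conjugate $y'$ of $y$ is real, so $|j^2-y'^2|\leq(j^2+1)(y'^2+1)$ and $y'^2+t\geq t$. Therefore
$$N(z)\leq b\,N(y^2+1)^{n+1}\leq b^{n+2}<t\leq N(y^2+t).$$
It follows that $z=0$.
\end{proof}

For totally real rings this is all that is needed. In general we must first define a totally real subset containing $\Z$. We use the following known fact (compare \cite[\S2]{Sp2}).

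\begin{lemma}\label{realunit}
If $u$ is a unit of $\OO_{\Qcm}$ and $u\equiv1\pmod m$ for an integer $m\geq3$, then $u\in\Qtr$.
\end{lemma}
\begin{proof}
The conjugates of the algebraic integer $(u/\bar u-1)/m$ have absolute value at most $2/3$. Hence $u=\bar u$.
\end{proof}

For a ring $R$ of algebraic integers let $A=R[X]/(X^4+1)$, and put
$$W(R)=\{x\in R\colon \forall\varepsilon\in A^\times\ \exists\delta\in A^\times\quad \delta-1-x(\varepsilon-1)\in(\varepsilon-1)^2A\}.$$
Since $A$ is $R^4$ with fixed polynomial operations, $W(R)$ is defined in $R$ by a formula that does not depend on $R$. This is the construction of Mazur, Rubin and Shlapentokh \cite{MRS1}, applied to an extension ring as in \cite{Sp3}. We also follow \cite{MRS1} in taking norms of the congruence, but we take them down to $\Qcm$, where Lemma \ref{realunit} applies.

\begin{lemma}\label{W}
Let $L$ be a non-big extension of a totally real field $K$, and let $R$ be a subring of $\OO_L$. Then $\Z\subset W(R)\subset\Ztr$.
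\end{lemma}
\begin{proof}
For $n\in\Z$ take $\delta=\varepsilon^n$; this gives $\Z\subset W(R)$. Let $x,x'\in W(R)$. If $\delta$ is a witness for $(x,\varepsilon)$ and $\delta'$ is a witness for $(x',\delta)$, then $\delta'$ is a witness for $(xx',\varepsilon)$. So $W(R)$ is closed under multiplication.

Let $p$ and $s$ be as in the definition of non-big, and fix a valuation $v$ on $\Qa$ with $v(p)=1$. As $\Qcm/K$ is Galois, the degree $[L_1\Qcm:\Qcm]$ divides $[L_1:K]$ for every finite subextension $L_1$ of $L/K$. Thus the degree of each finite subextension of $L\Qcm/\Qcm$ has valuation at most $s$. Let $\pi\colon A\to L\Qcm$ be the $R$-algebra map sending $X$ to $(1+i)/\sqrt2$.

Fix $x\in W(R)$, and put $E=\Qcm(x)$, $r=[E:\Qcm]$ and $\Tr=\Tr_{E/\Qcm}$. Suppose that $\eta\in E\cap\pi(A^\times)$ satisfies $\eta\neq1$ and $\eta\equiv1\pmod{p^2}$. For $j,k\in\mathbb N$ put
$$e_j=\eta^{p^j},\qquad t_{j,k}=\Tr\big(x^k(e_j-1)\big).$$
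The binomial theorem gives $e_j\equiv1\pmod{p^{j+2}}$ and
\begin{equation}\label{growth}
v(e_j-1)=v(\eta-1)+j.
\end{equation}
We claim that
\begin{equation}\label{trace}
v\big(t_{j,k}-\overline{t_{j,k}}\big)\geq2j-s.
\end{equation}
Indeed, since $x^k\in W(R)$, there is a unit $d$ of $\OO_{L\Qcm}$ with $d\equiv1+x^k(e_j-1)\pmod{p^{2j+4}}$. Let $n=[E(d):E]$, so that $v(n)\leq s$. Multiplying the conjugates of this congruence over $\Qcm$, we get
$$\Norm_{E(d)/\Qcm}(d)\equiv1+n\,t_{j,k}\pmod{p^{2j+4}}.$$
The left side is a unit congruent to $1$ modulo $p^2$, so it is real by Lemma \ref{realunit}. Hence $p^{2j+4}$ divides $n(t_{j,k}-\overline{t_{j,k}})$, and \eqref{trace} follows. We apply this to two choices of $\eta$.

First let $\eta$ be a suitable power of $1+\sqrt2=\pi(1+X-X^3)$. Then $e_j\in\Qtr$ and $t_{j,k}=(e_j-1)\Tr(x^k)$. Letting $j\to\infty$ in \eqref{growth} and \eqref{trace}, we find that $\Tr(x^k)$ is real for every $k$. By Newton's identities, the minimal polynomial of $x$ over $\Qcm$ has coefficients in $\Qtr$. So $[\Qtr(x):\Qtr]=r$, and $E$ is quadratic over $\Qtr(x)$. Let $c$ be the automorphism of $E$ that fixes $\Qtr(x)$ and sends $i$ to $-i$. Writing $z\in E$ in the basis $1,x,\dots,x^{r-1}$ shows that $\Tr(cz)=\overline{\Tr(z)}$.

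Now suppose that $F=\Q(x)$ is not totally real, say with $r_1$ real places and $r_2\geq1$ complex places. The field $F(i)$ is quadratic over $F$. Its unit rank is $r_1+2r_2-1$, while that of $F$ is $r_1+r_2-1$. Hence $F(i)$ has a unit $\eta$ of infinite order with $\eta\,c(\eta)=1$. After passing to a power, we may assume that $\eta\equiv1\pmod{p^2}$ and that $\eta$ lies in the order $\Z[x,i]$. Then $\eta=a+bi$ with $a,b\in\Z[x]\subset R$ and $a^2+b^2=1$, so $\eta=\pi(a+bX^2)\in\pi(A^\times)$.

For this $\eta$ we have
$$c(e_j)-1=e_j^{-1}-1\equiv-(e_j-1)\pmod{p^{2j+4}},$$
and therefore $\overline{t_{j,k}}\equiv-t_{j,k}\pmod{p^{2j+4}}$. By \eqref{trace}, $v(2t_{j,k})\geq2j-s$. Let $x_0^*,\dots,x_{r-1}^*$ be the basis dual to $1,x,\dots,x^{r-1}$ for the trace form. Then $e_j-1=\sum_{k<r}t_{j,k}x_k^*$, so $v(e_j-1)\geq2j-C$ with $C$ independent of $j$. This contradicts \eqref{growth}. Thus $x$ is totally real.
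\end{proof}

The main theorem now follows by an induction formula in the style of \cite{JR}.

\begin{mainthm}
One formula without parameters defines $\Z$ in every subring $R$ of $\OO_L$, for every non-big extension $L$ of a totally real field. Hence $\Th(R)$ is undecidable, and so is $\Th(L)$ whenever $\OO_L$ is definable in $L$.
\end{mainthm}
\begin{proof}
With divisibility taken in $R$, let $\varphi(y)=\varphi(y;b,t,m)$ be the formula
$$y\in W(R)\ \wedge\ y^2+1\mid b\ \wedge\ y^2+t\mid m,$$
and let $\theta(x)$ be
$$\exists b,t,m\ \Big[\,b\neq0\ \wedge\ \varphi(0)\ \wedge\ \forall y\,\big(\varphi(y)\wedge y\neq x\to\varphi(y+1)\big)\Big].$$
If $x=n\in\mathbb N$, choose $b,t,m$ as in Lemma \ref{finite}. By Lemmas \ref{finite} and \ref{W}, $\varphi$ defines exactly $\{0,\pm1,\dots,\pm n\}$, so $\theta(n)$ holds. If $\theta(x)$ holds and $x\notin\mathbb N$, then $\varphi(n)$ holds for all $n\in\mathbb N$ by induction. This gives $n^2+1\leq N(b)$ for all $n$, which is absurd. So $\theta(x)\vee\theta(-x)$ defines $\Z$ in $R$.

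A ring in which $\Z$ is definable, even with parameters, interprets a model of R. Robinson's finitely axiomatized theory $Q$ and is therefore undecidable. This proves the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fields}]
Extending work of Videla \cite{V}, Shlapentokh \cite{S} proved that $\OO_L$ is definable in $L$, with parameters allowed, for the fields that she calls $q$-bounded. These include every Galois extension of $\Q$ with finite local degrees. So the first assertion follows from the Main Theorem.

For the second, note that $K^{(d)}$ is Galois over $\Q$. Its local degrees are finite, because a finite extension of $\Q_\ell$ has only finitely many extensions of degree at most $d$. Finally $\Gal(K^{(d)}/K)$ has exponent dividing $d!$, so any prime $p>d$ shows that $K^{(d)}/K$ is non-big.
\end{proof}

\section{Existential undecidability}

In this section we write $\OO=\Ztr$. A relation is \emph{diophantine} if it is defined by a positive existential formula without parameters. For $x,y\in\Qtr$, write $x\preceq y$ if all conjugates of $y-x$ are nonnegative. On $\OO$ this relation is diophantine, since it says that $y-x$ is a square. So is the condition $x\neq0$, which is well known to be equivalent to $\exists y,z\ \big(xy=(2z-1)(3z-1)\big)$. Inclusions between ideals with given finite lists of generators are clearly diophantine.

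For a nonzero fractional ideal $\fc$ of a number field $F$, put $N(\fc)=(\Norm\fc)^{1/[F:\Q]}$. This does not change when $F$ is enlarged, and it agrees with the earlier notation on principal ideals. Absolute values are normalized to extend the usual ones on $\Q$. For a non-archimedean one we put $|\fc|=\max_{c\in\fc}|c|$.

The plan is to represent integers by degrees of cyclotomic numbers, and to express polynomial inequalities between these degrees as inequalities between norms of ideals. The witnesses will come from R. Rumely's Fekete--Szeg\H{o} theorem \cite[Theorem 0.3]{Ru}, of which we need the following case.

\begin{thm}[Rumely]\label{rumely}
Let $F$ be a totally real number field, and let $\mathfrak X=\{\rho_0=\infty,\rho_1,\dots,\rho_r\}\subset\mathbb P^1(\Qa)$ be stable under $\Gal(\Qa/F)$. For each place $v$ of $F$ let $E_v\subset\mathbb P^1(\mathbb C_v)$ be bounded away from $\mathfrak X$ and stable under the continuous automorphisms of $\mathbb C_v/F_v$. Assume that:
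\begin{enumerate}[(a)]
\item for real $v$, the set $E_v$ is a finite union of nondegenerate compact real intervals;
\item for finite $v$, the set $E_v$ has the form $\{x\colon|h(x)|_v\leq1\}$ with $h\in\mathbb C_v(x)$ nonconstant;
\item for almost all $v$, the set $E_v$ is the complement of the residue classes of the points of $\mathfrak X$.
\end{enumerate}
If the Green's matrix $\Gamma$ is negative definite, that is, if the Cantor capacity exceeds $1$, then there are infinitely many $x\in\Qa$ all of whose conjugates over $F$ lie in $E_v$, for every $v$.
\end{thm}

Up to a positive factor, $\Gamma=\sum_w\frac{[F'_w:\Q_w]}{[F':\Q]}\Gamma_w$, where $w$ runs over the places of $F'=F(\rho_1,\dots,\rho_r)$. If $w$ lies over $v$, the off-diagonal entries of $\Gamma_w$ are the values $G(\rho_i,\rho_j;E_v)\geq0$ of the Green's function. Its $i$-th diagonal entry is $-\log\operatorname{cap}\phi_i(E_v)$, where $\operatorname{cap}$ is logarithmic capacity, $\phi_0(x)=x$, and $\phi_i(x)=1/(x-\rho_i)$ for $i\geq1$. No entry increases when $E_v$ is enlarged.

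The next lemma is in the spirit of R. Robinson's theorem on conjugate units in intervals \cite{RR}.

\begin{lemma}\label{exist}
Let $F$ be a totally real number field, let $a\in F$, and let $\fc$ be a fractional ideal of $F$ with $N(\fc)<1$. Let $Y\subset\Qa$ be a finite set, stable under $\Gal(\Qa/F)$, each element of which has a conjugate over $\Q$ in $(-2,2)$. Then there are infinitely many $x\in\Qtr$ with $-2\preceq x\preceq2$ such that, for every non-archimedean absolute value on $\Qa$,
$$|x-a|\leq|\fc|\qquad\text{and}\qquad|x-\rho|=\max(|\fc|,|a-\rho|)\quad(\rho\in Y).$$
In particular, if $Y=\{a\}$, then $(x-a)\OO=\fc\OO$.
\end{lemma}
\begin{proof}
Take $\mathfrak X=Y\cup\{\infty\}$. For finite $v$ let
$$E_v=\{x\in\mathbb C_v\colon|x-a|_v\leq|\fc|_v,\ \ |x-\rho|_v\geq|\fc|_v\text{ for all }\rho\in Y\}.$$
The points of $E_v$ satisfy the conditions in the statement. This set is a closed disc of radius $|\fc|_v$ with finitely many open discs of the same radius removed, so its capacity is $|\fc|_v$. Condition (c) is clear. Condition (b) holds with $h=(x-a)/\gamma+\sum\gamma/(x-\rho)$, where $|\gamma|_v=|\fc|_v$ and the sum has one $\rho$ from each removed disc. For real $v$ and small $\epsilon>0$ let
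$$E_v=\{x\in[-2,2]\colon|x-\rho|_v\geq\epsilon\text{ for all }\rho\in Y\}.$$

Let $\epsilon$ decrease to $0$. The off-diagonal entries of $\Gamma$ are nonnegative and do not increase, so they stay bounded. At the real places the capacity of $E_v$ tends to that of $[-2,2]$, which is $1$. Hence $\Gamma_{00}$ tends to $\log N(\fc)<0$. For $i\geq1$ there is an archimedean place of $F'$ at which $\rho_i\in(-2,2)$. There $\phi_i(E_v)$ contains an interval whose length tends to infinity, so $\Gamma_{ii}\to-\infty$. Thus $\Gamma$ is negative definite for small $\epsilon$, and Theorem \ref{rumely} applies.
\end{proof}

In the opposite direction we have the classical discriminant estimate.

\begin{lemma}\label{disc}
Let $\fc$ be a fractional ideal of a totally real number field $F$. Let $x\in\fc\OO$ satisfy $-2\preceq x\preceq2$ and $d=[F(x):F]\geq2$. Then
$$\log N(\fc)\leq\frac{\log(4d)}{d-1}.$$
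\end{lemma}
\begin{proof}
Let $x_1,\dots,x_d$ be the conjugates of $x$ over $F$. They lie in $\fc\OO$, so $D=\prod_{i<j}(x_i-x_j)^2$ is a nonzero element of $\fc^{d(d-1)}$. Let $T_0=1$, and define $T_j$ for $j\geq1$ by $T_j(z+z^{-1})=z^j+z^{-j}$. The polynomial $T_j$ is monic of degree $j$ and is bounded by $2$ on $[-2,2]$. Hence $D=\det\big(T_{j-1}(x_i)\big)^2$, and by Hadamard's inequality every conjugate of $D$ is at most $(4d)^d$. So $N(\fc)^{d(d-1)}\leq N(D)\leq(4d)^d$.
\end{proof}

By Kronecker's theorem, the diophantine set $\Lambda=\{x\in\OO\colon0\preceq x\preceq4\}$ consists of the numbers $2-\zeta-\zeta^{-1}$ with $\zeta$ a root of unity. For $\zeta\neq1$, such a number is a non-unit exactly when $\zeta$ has prime power order. Springer \cite{Sp3} uses this to define the roots of unity of prime power order, by a formula that is not existential. To get an existential one we need a case of a theorem of M. Baker, S. Ih and R. Rumely \cite{BIR}.

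\begin{thm}[Baker, Ih, Rumely]\label{bir}
Let $\alpha$ be a nonzero algebraic integer that is not a root of unity. Then $\zeta-\alpha$ is a unit for only finitely many roots of unity $\zeta$.
\end{thm}

\begin{lemma}\label{proper}
The set $\{(b_1,b_2)\in\OO^2\colon b_1\neq0,\ b_1\OO+b_2\OO\neq\OO\}$ is diophantine in $\OO$.
\end{lemma}
\begin{proof}
Let $a$ be either of the numbers $1\pm\sqrt2$, and write $a=\alpha+\alpha^{-1}$. Then $\alpha$ is a unit. It is not a root of unity, since $a$ has a conjugate greater than $2$. Suppose that $z\in\OO^\times$ and $-2\preceq a+1/z\preceq2$. Then $a+1/z=\zeta+\zeta^{-1}$ for a root of unity $\zeta$, and
$$1/z=\zeta^{-1}(\zeta-\alpha)(\zeta-\alpha^{-1}).$$
So $\zeta-\alpha$ is a unit. By Theorem \ref{bir} there are only finitely many such $z$. Fix a nonzero polynomial $g$ with integer coefficients that vanishes at all of them, for both values of $a$.

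We claim that the set is defined by
$$b_1\neq0\ \wedge\ \exists a,z\ \big[a^2=2a+1\ \wedge\ z\mid b_1\ \wedge\ z\mid b_2\ \wedge\ (az+1)^2\preceq4z^2\ \wedge\ g(z)\neq0\big].$$
If this holds, then $z$ is a common divisor of $b_1$ and $b_2$, and it is not a unit by the choice of $g$. Conversely, suppose that $b_1\neq0$ and that $b_1,b_2$ generate a proper ideal $\fb$ in the integers of $F=\Q(\sqrt2,b_1,b_2)$. The number $a=1-\sqrt2$ lies in $(-2,2)$, and $N(\fb^{-1})<1$. Lemma \ref{exist} gives infinitely many $x$ with $-2\preceq x\preceq2$ and $(x-a)\OO=\fb^{-1}\OO$. For each of them $z=1/(x-a)$ generates $\fb\OO$, and $g(z)\neq0$ for all but finitely many.
\end{proof}

Let $\mathcal P$ be the set of nonzero non-units in $\Lambda$ that are coprime to $2$. It is diophantine by Lemma \ref{proper}. Its elements are the numbers $\lambda=2-\zeta-\zeta^{-1}$ for which the order $m(\lambda)>1$ of $\zeta$ is a power of an odd prime $p(\lambda)$.

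We recall some standard facts \cite{W}. The field $\Q(\lambda)$ has degree $\deg\lambda=\phi(m(\lambda))/2$, where $\phi$ is Euler's function, and its ring of integers is $\Z[\lambda]$. Only $p(\lambda)$ can ramify in it. This prime is totally ramified, and $\Z[\lambda]/(\lambda)=\mathbb F_{p(\lambda)}$. Another prime splits completely if and only if it is $\pm1$ modulo $m(\lambda)$. Two elements $\lambda,\mu\in\mathcal P$ are coprime if and only if $p(\lambda)\neq p(\mu)$.

For $\lambda\in\mathcal P$ put
$$D(\lambda)=\{c_1-c_2\colon c_1,c_2\in\OO,\ \lambda c_1\in\Lambda,\ \lambda c_2\in\Lambda\}.$$
For $\lambda,\mu\in\mathcal P$, write $\lambda\rhd\mu$ if they are coprime and $\lambda\OO+(\mu-c)\OO\neq\OO$ for some $c\in D(\lambda)$. The relations $c\in D(\lambda)$ and $\lambda\rhd\mu$ are diophantine.

\begin{lemma}\label{split}
Let $\lambda,\mu\in\mathcal P$. Then $D(\lambda)\subset\Z[\lambda]$, and $\lambda\rhd\mu$ if and only if $p(\lambda)\equiv\pm1\pmod{m(\mu)}$.
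\end{lemma}
\begin{proof}
Write $\lambda=2-\zeta-\zeta^{-1}$ and $p=p(\lambda)$. Suppose that $\lambda$ divides $2-\xi-\xi^{-1}$, with $\xi$ a root of unity. Then $\xi$ has $p$-power order, and comparing valuations at $p$ shows that this order is at most $m(\lambda)$. So $\xi=\zeta^n$ for some $n\geq1$. Conversely, for each $n\geq1$ the quotient
$$\frac{2-\zeta^n-\zeta^{-n}}{\lambda}=\zeta^{1-n}(1+\zeta+\dots+\zeta^{n-1})^2$$
lies in $\Z[\lambda]$ and is congruent to $n^2$ modulo $\lambda$. Every element of $\mathbb F_p$ is a difference of two squares. Hence $D(\lambda)$ is contained in $\Z[\lambda]$ and meets every residue class of $\Z[\lambda]/(\lambda)$.

Thus $\lambda\rhd\mu$ says that $p\neq p(\mu)$ and that the minimal polynomial of $\mu$ has a root modulo $p$. As $\Z[\mu]$ is the ring of integers of the Galois field $\Q(\mu)$, this holds exactly when $p\neq p(\mu)$ and $p$ splits completely in $\Q(\mu)$.
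\end{proof}

We come to the central step. A polynomial is \emph{multilinear} if it has degree at most $1$ in each variable.

\begin{lemma}\label{multi}
Let $G\in\Z[Y_1,\dots,Y_k]$ be multilinear, with $k\geq1$. The set of tuples of pairwise coprime $\mu_1,\dots,\mu_k\in\mathcal P$ such that
$$G(\deg\mu_1,\dots,\deg\mu_k)\leq0$$
is diophantine in $\OO$, by a formula that can be computed from $G$.
\end{lemma}
\begin{proof}
Write
$$2G-1=\sum_{S\subset\{1,\dots,k\}}e_S\prod_{i\notin S}Y_i\qquad(e_S\in\Z).$$
Let $\mu_1,\dots,\mu_k\in\mathcal P$ be pairwise coprime, and let $g$ be the value of $2G-1$ at $(\deg\mu_1,\dots,\deg\mu_k)$. This is an odd integer, and we must express that $g<0$.

Suppose that $\lambda\in\mathcal P$ is coprime to all the $\mu_i$, and that $c_1,\dots,c_k\in D(\lambda)$ satisfy
\begin{equation}\label{ci}
\lambda\OO+(\mu_i-c_i)\OO\neq\OO\qquad(1\leq i\leq k).
\end{equation}
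Put $p=p(\lambda)$ and $F=\Q(\lambda,\mu_1,\dots,\mu_k)$. Let $\fa_S$ be the ideal of $\OO_F$ generated by $\lambda$ and the elements $\mu_i-c_i$ with $i\in S$, and put $\fc=\prod_S\fa_S^{e_S}$.

We compute $N(\fc)$. The fields $\Q(\lambda),\Q(\mu_1),\dots,\Q(\mu_k)$ have pairwise coprime discriminants. So $\Delta=[F:\Q]$ equals $\deg\lambda\cdot\prod_i\deg\mu_i$, and the ring of integers of $\Q(\lambda,\mu_i\colon i\in S)$ is the tensor product of $\Z[\lambda]$ and the rings $\Z[\mu_i]$, $i\in S$. Choose $n_i\in\Z$ with $c_i\equiv n_i\pmod\lambda$. By \eqref{ci}, $\Z[\mu_i]/(p,\mu_i-n_i)=\mathbb F_p$. Hence the quotient of that tensor product by the generators of $\fa_S$ is $\mathbb F_p$. It follows that
\begin{equation}\label{norm}
\log N(\fa_S)=\frac{\log p}{\deg\lambda\cdot\prod_{i\in S}\deg\mu_i}\qquad\text{and}\qquad\log N(\fc)=\frac{g\log p}{\Delta}.
\end{equation}

Now consider the assertion that there are $\lambda,\nu_1,\dots,\nu_8,\kappa\in\mathcal P$, $c_1,\dots,c_k\in D(\lambda)$ and $x\in\Qtr$ such that:
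\begin{enumerate}[(i)]
\item $\mu_1,\dots,\mu_k,\lambda,\nu_1,\dots,\nu_8,\kappa$ are pairwise coprime, and \eqref{ci} holds;
\item $\nu_j\rhd\lambda$, $\nu_j\rhd\mu_i$ and $\kappa\rhd\nu_j$ for all $i,j$;
\item $-2\preceq x\preceq2$ and $x\OO=\kappa\fc\OO$.
\end{enumerate}
Write $x=u/w$ with $u,w\in\OO$ and $w\neq0$. Then (iii) becomes
$$u^2\preceq4w^2\qquad\text{and}\qquad u\prod_{e_S<0}\fa_S^{-e_S}\,\OO=w\kappa\prod_{e_S>0}\fa_S^{e_S}\,\OO.$$
These ideals have explicit generators. So the assertion is given by a positive existential formula computable from $G$. We show that it holds if and only if $g<0$.

Assume that $g<0$. By Dirichlet's theorem we can choose $\lambda$ so that $m(\lambda)$ is a prime congruent to $1$ modulo all the $m(\mu_i)$. Lemma \ref{split} provides the $c_i$, and $N(\fc)<1$ by \eqref{norm}. Next choose the $\nu_j$ so that the $m(\nu_j)$ are distinct primes congruent to $1$ modulo $m(\lambda)\prod_im(\mu_i)$. Finally choose $\kappa$ so that $q=m(\kappa)$ is a large prime congruent to $1$ modulo all the $m(\nu_j)$. Then (i) and (ii) hold. Since $N(\kappa)=q^{2/(q-1)}$ tends to $1$, we have $N(\kappa\fc)<1$ for large $q$. Lemma \ref{exist}, applied over $F(\kappa)$ with $a=0$ and $Y=\{0\}$, gives an $x$ as in (iii).

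Conversely, assume (i)--(iii). Put $M=m(\lambda)\prod_im(\mu_i)$ and $q=p(\kappa)$. Note that $M\geq15$ and $\Delta\leq M/4$. By (i), (ii) and Lemma \ref{split}, $M$ divides each $p(\nu_j)^2-1$, and $\prod_jm(\nu_j)$ divides $q^2-1$. Hence
$$q^2>\prod_{j=1}^8p(\nu_j)>M^4,$$
and so $\deg\kappa\geq(q-1)/2\geq M^2/2$.

Let $v$ be a valuation on $\Qa$ with $v(q)=1$. The ideal $\fc$ involves only primes above $p\neq q$, so $v(x)=v(\kappa)=1/\deg\kappa$. As $q$ is unramified in $F$, this forces
$$d=[F(x):F]\geq\deg\kappa\geq M^2/2.$$
We also have $x\in\fc\OO$, and $\log(4d)/(d-1)$ decreases with $d$. So \eqref{norm} and Lemma \ref{disc} give
$$\frac{g\log p}{\Delta}\leq\frac{\log(2M^2)}{M^2/2-1}<\frac4M\leq\frac1\Delta.$$
Since $\log p>1$, we get $g<1$. As $g$ is odd, $g<0$.
\end{proof}

The last lemma takes care of finite extensions. For $L=\Qcm$ it is due to Springer \cite{Sp2}.

\begin{lemma}\label{descent}
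If $L$ is a finite extension of $\Qtr$, then $\OO$ is diophantine in $\OO_L$.
\end{lemma}
\begin{proof}
Let $E\supset L(i)$ be a finite Galois extension of $\Qtr$, and put $n=[E:\Qcm]$. Each embedding of $E$ into $\mathbb C$ determines a complex conjugation $c\in\Gal(E/\Qtr)$, and $c(i)=-i$. An element fixed by all these $c$ is totally real. Let $V$ be the $\Qtr$-span of the fixed fields $E^c$. For the trace form of $E/\Qtr$, the orthogonal complement of $E^c$ is $\{z\colon cz=-z\}$. Hence $V^\perp=i\Qtr$.

Choose a finite set $\Omega$ of nonzero algebraic integers that spans $V$, with each element lying in some $E^c$. Put
$$f(T)=\prod_{\omega\in\Omega}\ \prod_{j=1}^n\ \prod_{\omega'}(1+3j\omega'T)\in\Z[T],$$
where $\omega'$ runs over the conjugates of $\omega$ over $\Q$. Then $f(0)=1$, and each root of $f$ has a real conjugate. We claim that
$$\OO=\{y_1-y_2\colon y_1,y_2\in\OO_L,\ f(y_1)f(y_2)\in\OO_L^\times\}.$$

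Suppose that $y\in\OO_L$ and that $f(y)$ is a unit, and let $\omega\in\Omega$. Each $1+3j\omega y$ with $0\leq j\leq n$ is a unit. By Lemma \ref{realunit}, the polynomial $\Norm_{E/\Qcm}(1+T\omega y)$ takes real values at $T=0,3,\dots,3n$. Its degree is at most $n$, so its coefficients are real. In particular $\Tr_{E/\Qcm}(\omega y)$ is real, which means that $\Tr_{E/\Qtr}(i\omega y)=0$. Thus $iy\in V^\perp$, and $y\in\OO$.

Conversely, let $b\in\OO$. Every root of $f(T)f(T+b)$ has a real conjugate, because $b$ is totally real. Let $Y$ be the set of these roots divided by a large positive integer $t$. Apply Lemma \ref{exist} to $Y$ with $F=\Q(b)$, $a=0$ and $\fc=(1/t)$, and put $y=tx$. Then $y\in\OO$. For every root $\rho$ of $f$ and every non-archimedean absolute value we have
$$|y-\rho|=\max(1,|\rho|)=\max(1,|\rho-b|)=|y+b-\rho|.$$
Since $f$ is primitive, Gauss's lemma gives $|f(y)|=|f(y+b)|=1$. So $f(y)$ and $f(y+b)$ are units, and $b=(y+b)-y$.
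\end{proof}

We can now prove our second theorem.

\begin{htpthm}
For every finite extension $L$ of $\Qtr$, Hilbert's tenth problem over $\OO_L$ is unsolvable.
\end{htpthm}
\begin{proof}
Let a polynomial equation over $\Z$ be given. By introducing copies of its variables, we turn it into an equivalent system of multilinear equations. Now replace each variable by an expression $Y_1+Y_2+Y_3-Y_4-Y_5-Y_6$, using six new variables each time. This gives a multilinear system $G_1=\dots=G_r=0$ in variables $Y_1,\dots,Y_k$. Any integer solution of this system yields one of the given equation.

Conversely, if the given equation has an integer solution, then the system has a solution with $Y_i=(\ell_i-1)/2$ for distinct odd primes $\ell_i$. To see this, recall Vinogradov's theorem \cite[Chapter 3]{Va}: a large odd number $B$ has at least a constant times $B^2/(\log B)^3$ representations as a sum of three primes. Only $O((h+1)B)$ of them repeat a prime or use a prime from a given set of size $h$. So for any $n\in\Z$ and large odd $B$, we can write $B+2n$ and $B$ as sums of three primes, with all six primes odd, distinct, and different from those already used. The corresponding expression has the value $n$.

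Thus the given equation is solvable in $\Z$ if and only if there are pairwise coprime $\mu_1,\dots,\mu_k\in\mathcal P$ with
$$G_j(\deg\mu_1,\dots,\deg\mu_k)\leq0\quad\text{and}\quad-G_j(\deg\mu_1,\dots,\deg\mu_k)\leq0\qquad(1\leq j\leq r).$$
By Lemmas \ref{multi} and \ref{descent}, this is expressed by a positive existential sentence about $\OO_L$ that can be computed from the equation.

It remains to reduce the sentence to a single equation. Disjunctions are handled by products. For conjunctions use the form $U^\ell-2V^\ell$, where $\ell>[L:\Qtr]$ is an odd prime. It has no nontrivial zero in $L$, because $T^\ell-2$ has no root in $\Qtr$ and so is irreducible there. The theorem now follows from the unsolvability of Hilbert's tenth problem over $\Z$ \cite{DPR,M}.
\end{proof}

The numbers produced by Lemma \ref{exist} need not lie in any given proper subfield of $\Qtr$. For this reason our method does not settle Hilbert's tenth problem for the rings of integers of $\Q^{(2)}$ and $\Qab$. We also do not know whether $\Z$ is diophantine in $\Ztr$, or whether the field $\Qab$ is decidable.

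\begin{thebibliography}{99}

\bibitem{BIR} M. Baker, S. Ih and R. Rumely, \emph{A finiteness property of torsion points}, Algebra Number Theory 2 (2008), 217--248.

\bibitem{DPR} M. Davis, H. Putnam and J. Robinson, \emph{The decision problem for exponential diophantine equations}, Ann. of Math. 74 (1961), 425--436.

\bibitem{DL} J. Denef and L. Lipshitz, \emph{Diophantine sets over some rings of algebraic integers}, J. London Math. Soc. 18 (1978), 385--391.

\bibitem{VD} L. van den Dries, \emph{Elimination theory for the ring of algebraic integers}, J. Reine Angew. Math. 388 (1988), 189--205.

\bibitem{FP} A. Fehm and S. Petersen, \emph{On the rank of abelian varieties over ample fields}, Int. J. Number Theory 6 (2010), 579--586.

\bibitem{FHV} M. Fried, D. Haran and H. V\"olklein, \emph{Real Hilbertianity and the field of totally real numbers}, Contemp. Math. 174 (1994), 1--34.

\bibitem{K} J. Koenigsmann, \emph{Undecidability in number theory}, Lecture Notes in Math. 2111, Springer, 2014, 159--195.

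\bibitem{MUV} C. Martinez-Ranero, J. Utreras and C. R. Videla, \emph{Undecidability of $\Q^{(2)}$}, Proc. Amer. Math. Soc. 148 (2020), 961--964.

\bibitem{M} Yu. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR 191 (1970), 279--282.

\bibitem{MRS1} B. Mazur, K. Rubin and A. Shlapentokh, \emph{Defining $\Z$ using unit groups}, Acta Arith. 214 (2024); arXiv:2303.02521.

\bibitem{MRS3} B. Mazur, K. Rubin and A. Shlapentokh, \emph{Existential definability and diophantine stability}, J. Number Theory 254 (2024), 1--64.

\bibitem{MRS2} B. Mazur, K. Rubin and A. Shlapentokh, \emph{The first-order theory of the ring of integers of any abelian extension of $\Q$ is undecidable}, arXiv:2611.19103 (2026).

\bibitem{JR} J. Robinson, \emph{On the decision problem for algebraic rings}, Studies in Mathematical Analysis and Related Topics, Stanford Univ. Press, 1962, 297--304.

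\bibitem{RR} R. M. Robinson, \emph{Intervals containing infinitely many sets of conjugate algebraic units}, Ann. of Math. 80 (1964), 411--428.

\bibitem{Ru} R. Rumely, \emph{Capacity theory with local rationality: the strong Fekete--Szeg\H{o} theorem on curves}, Math. Surveys Monogr. 193, Amer. Math. Soc., 2013.

\bibitem{S} A. Shlapentokh, \emph{First-order decidability and definability of integers in infinite algebraic extensions of the rational numbers}, Israel J. Math. 226 (2018), 579--633.

\bibitem{Sp1} C. Springer, \emph{Undecidability, unit groups, and some totally imaginary infinite extensions of $\Q$}, Proc. Amer. Math. Soc. 148 (2020), 4705--4715.

\bibitem{Sp2} C. Springer, \emph{Definability and decidability for rings of integers in totally imaginary fields}, Bull. London Math. Soc. 56 (2024); arXiv:2207.00140.

\bibitem{Sp3} C. Springer, \emph{Definability and undecidability via the torsion subgroup of units}, arXiv:2609.27210 (2026).

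\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{VV} X. Vidaux and C. R. Videla, \emph{A note on the Northcott property and undecidability}, Bull. London Math. Soc. 48 (2016), 58--62.

\bibitem{V} C. R. Videla, \emph{Definability of the ring of integers in pro-$p$ Galois extensions of number fields}, Israel J. Math. 118 (2000), 1--14.

\bibitem{W} L. C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\end{thebibliography}

\end{document}
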